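\documentclass{article}
\usepackage{amsmath,amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\D{{\mathbb D}}
\def\B{{\mathbb B}}
\def\OO{{\mathcal O}}
\def\FF{{\mathcal F}}
\def\Tr{{\rm Tr}}
\def\Trd{{\rm Trd}}
\def\Nm{{\rm N}}
\def\SL{{\rm SL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\begin{document}

\title{Self-adjoint operators having bounded invariants, and the failure
of the Hasse principle for sums of three squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A rational binary form is a sum of $s$ squares of forms as soon as it is
one over every completion of $\Q$, provided that $s\neq3$. We prove that
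for $s=3$ this principle fails for a positive proportion of the integral
binary forms of each even degree $n\geq4$. The same is true of
representation by any anisotropic ternary quadratic form.

The proof combines a reciprocity law, which relates the representations
of different multiples of one form, with an upper bound for the number of
integral orbits of self-adjoint operators on non-split quadratic spaces
and on quaternionic skew-Hermitian spaces.
\end{abstract}

\section{Introduction}

\subsection{Sums of squares of binary forms}

A binary form $f(x,y)$ of degree $n=2m$ is a {\it sum of $s$ squares over
a field $k$} if $f=g_1^2+\cdots+g_s^2$ for binary forms $g_i$ of degree
$m$ over $k$. We order integral binary forms by their {\it height}, the
largest absolute value of a coefficient. A set of forms has {\it positive
proportion} if its lower density in this ordering is positive.

Landau~\cite{La} proved that every positive semidefinite rational binary
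form is a sum of eight squares over $\Q$. Pourchet~\cite{Po} lowered
eight to five, and showed that a form is a sum of four squares over $\Q$
if it is one over $\R$ and over every $\Q_p$. The corresponding statements
for one and two squares are elementary. Hence the Hasse principle holds
for sums of $s$ squares whenever $s\neq3$.

For three squares it holds when $n\leq2$, by the Hasse--Minkowski theorem.
When $n\geq4$ the problem changes character. As in the work of Cassels,
Ellison and Pfister~\cite{CEP} and of Huisman and Mah\'e~\cite{HM}, a
representation corresponds to a rational divisor class of a special kind
on the curve $z^2=-f(x,y)$, which now has positive genus. To our
knowledge, it has not been decided for any $n\geq 4$ whether the local
conditions suffice for almost all forms. We show that they never do.

\begin{theorem}\label{squares}
Let $n\geq4$ be even. A positive proportion of integral binary forms of
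degree $n$ are sums of three squares over $\R$ and over $\Q_p$ for every
$p$, but are not sums of three squares over $\Q$.
\end{theorem}

For these forms, $f(x,1)$ is not even a sum of three squares in $\Q(x)$.
It matters that the local condition is imposed on {\it forms}. For odd
$p$, every polynomial is a sum of three squares in $\Q_p[x]$ if the
degrees of the summands are unrestricted, so the inhomogeneous condition
overlooks some local obstructions.

More generally, let $q$ be a ternary quadratic form over $\Q$. We say
that $q$ {\it represents $f$ over $k$} if $f=q(g_1,g_2,g_3)$ for binary
forms $g_i$ of degree $m$ over $k$, and that $q$ {\it locally represents}
$f$ if it does so over $\R$ and all $\Q_p$. Theorem~\ref{squares} is a
special case of the following result.

\begin{theorem}\label{main}
Let $q$ be an anisotropic ternary quadratic form over $\Q$, let $n\geq4$
be even, and let $M\geq1$. Let $f_0$ be an integral binary form of degree
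$n$ and nonzero discriminant that is locally represented by $q$. Then a
positive proportion of the integral binary forms $f\equiv f_0\pmod M$ of
degree $n$ are locally represented by $q$, but are not represented by $q$
over $\Q$.
\end{theorem}

Such an $f_0$ always exists: if $q\cong\langle a,b,c\rangle$ with
$a,b,c\in\Z$, take $ax^n+by^n$.

Witt~\cite{Wi} observed that Brauer classes over the function field of a
curve need not obey a local--global principle. Theorem~\ref{main} shows
that this is common in every genus, even for a fixed constant class.

\begin{corollary}\label{brauer}
Let $\B$ be a quaternion division algebra over $\Q$ and let $g\geq1$. For
a positive proportion of the curves $C:z^2=f(x,y)$ with $\deg f=2g+2$,
the algebra $\B$ is split by the function field $\Q_\nu(C)$ for every
place $\nu$, but not by $\Q(C)$.
\end{corollary}

The closest earlier results are those of Bhargava~\cite{Bh}, who showed
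that a positive proportion of plane cubics fail the Hasse principle, and
of Bhargava, Gross and Wang~\cite{BGW}, who showed that a positive
proportion of locally soluble hyperelliptic curves have no point of odd
degree. The latter theorem gives the analogue of Theorem~\ref{squares}
for an {\it isotropic} ternary form when $n\equiv2\pmod4$. It does not
apply to anisotropic forms, since the relevant curves are then never
locally soluble.

Our results are unconditional. We do not determine the density of the
failures, and the lower bound that the proof gives is very small.

\subsection{Counting self-adjoint operators having bounded invariants}

Bhargava and Gross~\cite{BG} described $2$-descent classes of
hyperelliptic Jacobians by self-adjoint operators on a split quadratic
space, in the case where $f$ is monic of odd degree.
Swaminathan~\cite{Sw} and Bhargava, Shankar and Swaminathan~\cite{BSS}
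found that a general squarefree leading coefficient $\ell$ can be
accommodated by asking that the operator have rank at most one modulo
$\ell$. In~\cite{BSS} such operators are counted in dimension four by
Poisson summation, and an extension to locally soluble curves of higher
genus is announced.

Our operators satisfy the same rank condition, but they act on a
quaternionic skew-Hermitian space when $4\mid n$ and on a non-split
quadratic space otherwise. In Theorem~\ref{count} we show that, in every
dimension, those with eigenvalues of size $\ell$ form $O(\ell^n)$ orbits,
and that congruence conditions lower this bound by their density. Away
from the cusp we argue as in~\cite{BSS}. In the cusp the rank condition
is not equidistributed, and we use it instead to recover the operator
modulo $\ell$ from a few small matrix entries.

\subsection{Self-adjoint operators and representations by ternary forms}

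An upper bound with an unspecified constant does not by itself show that
any form fails to be represented. We therefore consider many multiples of
each form at once.

\begin{itemize}
\item We fix a large finite set $R$ of auxiliary primes, and a family of
forms $f$ of positive density. Each $f$ has many locally represented
multiples $Df$, where $D$ is composed of primes in $R$ and one further
prime.
\item If all these multiples are represented over $\Q$, then reciprocity
forces their descent classes to be pairwise orthogonal at the primes of
$R$. Linear algebra then shows that one of these classes is trivial at
all the relevant primes.
\item That class yields an integral operator which avoids a fixed
proportion of the residue classes modulo each prime of $R$. By
Theorem~\ref{count}, this is possible for only a small proportion of
the forms $f$.
\end{itemize}

The description of twisting as the exchange of two isotropic lines in a
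local plane comes from the work of Mazur and Rubin~\cite{MR} and of
Poonen and Rains~\cite{PR}; we prove what we need of it directly.

The counting theorem is proved in Section~2. In Section~3 we construct
the operators and deduce the results stated above.

\section{The number of classes of self-adjoint operators having bounded
invariants}

Let $n=2m\geq4$. We treat two cases together.
\begin{itemize}
\item In the {\it orthogonal case}, $\D=\Q$, $\OO=\Z$ and $N=n$. The space
$W$ has dimension $N$ and carries a nondegenerate symmetric bilinear form
$\langle\,,\rangle$ that is {\it not hyperbolic}.
\item In the {\it quaternionic case}, $\D$ is a quaternion division algebra
over $\Q$, $\OO$ is a maximal order and $N=m$. The space $W$ is a right
$\D$-space of dimension $N$ with a nondegenerate skew-Hermitian form
$\langle\,,\rangle$, linear in the second variable.
\end{itemize}
Let $L\subset W$ be an $\OO$-lattice with $\langle L,L\rangle\subset\OO$.
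Let $\Gamma$ and $G$ be the isometry groups of $L$ and $W\otimes\R$. Let
$V$ be the space of self-adjoint operators on $W$, and $V_\Z$ the lattice
of those that preserve $L$. In both cases $V$ has dimension $d=n(n+1)/2$,
and its elements have (reduced) characteristic polynomials of degree $n$.

Call a prime $p$ {\it good} if $p$ is odd, $\D$ is split at $p$, and
$L_p=L\otimes\Z_p$ is self-dual. At a good prime the quaternionic case
reduces to the orthogonal one. Identify $\OO_p$ with $M_2(\Z_p)$, with
matrix units $E_{ij}$. The formula
\begin{equation}\label{morita}
\langle z,z'\rangle=(z,z')E_{12}\qquad(z,z'\in L_pE_{22})
\end{equation}
defines a symmetric bilinear form on the rank $n$ module $L_pE_{22}$.
This is Morita equivalence, and it respects dual lattices, endomorphisms
and adjoints. So in both cases $V_\Z/pV_\Z$ is the space $V(\F_p)$ of
self-adjoint operators on a nondegenerate $n$-dimensional quadratic space
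$\bar L_p$ over $\F_p$. Ranks modulo $p$ are taken on $\bar L_p$.

\begin{theorem}\label{count}
Let $\Omega$ be a compact set of monic separable real polynomials of
degree $n$. Let $R$ be a finite set of good primes, and for $r\in R$ let
$Y_r\subset V(\F_r)$ be a $\Gamma$-invariant set of density $\mu_r$. For
a product $\ell$ of distinct good primes outside $R$, let
$\mathcal N(\ell)$ be the number of $\Gamma$-orbits of operators
$T\in V_\Z$ such that
\begin{itemize}
\item[{\rm (a)}] the characteristic polynomial of $T/\ell$ lies in $\Omega$;
\item[{\rm (b)}] $T$ has rank at most one modulo each prime dividing $\ell$;
\item[{\rm (c)}] $T$ reduces to an element of $Y_r$ for each $r\in R$.
\end{itemize}
Then, as $\ell\to\infty$,
$$\mathcal N(\ell)\leq C\,\ell^n\prod_{r\in R}\mu_r+o(\ell^n),$$
where $C$ depends only on $L$ and $\Omega$.
\end{theorem}

In this section implied constants may depend on $L$, $\Omega$ and
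$\epsilon$. They depend on $R$ only where indicated.

\subsection{Reduction theory and averaging}

There is a compact set $\mathcal K\subset V_\R$ meeting the $G$-orbit of
every operator whose characteristic polynomial $P$ lies in $\Omega$.
Indeed, locally in $P$ we may identify $\R[x]/(P)$ with a fixed algebra
$A=\R^{r_1}\times\C^{r_2}$, in such a way that the image $\theta_P$ of $x$
varies continuously. Our operator is the image of $\theta_P$ under an
embedding of $A$ in $V_\R$. Such an embedding splits $W\otimes\R$ into
summands, each Morita equivalent to a quadratic space of dimension one
over $\R$ or $\C$. So there are finitely many embeddings up to $G$, and
the claim follows. The stabilizer of the operator is $A^\times[2]$, of
order at most $2^n$.

We average over a compact set of translates, following
\cite[\S2.3]{BS}. Let $G_0$ be a compact neighborhood of $1$ in $G$, and
let $\phi$ be the characteristic function of $G_0\cdot\mathcal K$. If $T$
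satisfies (a), then $\int_G\phi(g^{-1}\cdot T/\ell)\,dg\gg1$. Unfolding
gives
\begin{equation}\label{avg}
\mathcal N(\ell)\ll\int_{\Gamma\backslash G}\sum_T\phi(g^{-1}\cdot T/\ell)\,dg,
\end{equation}
the sum being over all $T$ that satisfy (a), (b) and (c).

The quotient $\Gamma\backslash G$ is covered by finitely many rational
translates of a Siegel set \cite[\S\S12--13]{Bo}. Let $h$ be the Witt
index of $W$. Each translate comes with a basis $e_1,\ldots,e_N$ of $W$,
which we may scale to lie in $L$. For $i\leq h$ the vectors
$e_i,e_{N+1-i}$ are isotropic and span mutually orthogonal hyperbolic
planes, and the other vectors span the anisotropic complement. Let
$\mathcal A$ be the set of $t\in G$ with $te_i=t_i^{-1}e_i$, where
$$0<t_1\ll t_2\ll\cdots\ll t_h\ll1,\qquad t_{N+1-i}=t_i^{-1},\qquad
t_i=1\quad(h<i\leq N-h).$$
The condition $t_h\ll1$ is correct because the relative root system has
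type $B$, $C$ or $BC$. In the orthogonal case this uses $N\geq2h+2$, which
holds since $W$ is not hyperbolic.

The translate of the Siegel set lies in the product of $\mathcal A$ with
a compact set. Haar measure on it contributes the factor
$\rho(t)\,d^\times t$, where
$$\rho(t)=\prod_{\substack{i<j\\ i+j\leq N}}t_it_j
\qquad\mbox{or}\qquad
\rho(t)=\prod_{\substack{i<j\\ i+j\leq N}}(t_it_j)^4\prod_{i\leq h}t_i^2$$
in the orthogonal and quaternionic cases respectively. This measure is
finite on $\mathcal A$. Hence (\ref{avg}) is bounded by a finite sum of
integrals
\begin{equation}\label{torus}
\int_{\mathcal A}\sum_T\psi(t^{-1}\cdot T/\ell)\,\rho(t)\,d^\times t,
\end{equation}
where $\psi\geq0$ is a fixed smooth function of compact support on
$V_\R$. (If $h=0$, then $\mathcal A$ is a point.)

Put $\sigma=1/(8d+8)$. We call the part of $\mathcal A$ where
$t_1\geq\ell^{-\sigma}$ the {\it main body}, and the rest the {\it cusp}.

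\subsection{Congruence conditions in the main body}

\begin{proposition}\label{body}
If $t_1\geq\ell^{-\sigma}$, then the sum in $(\ref{torus})$ is
$O(\ell^n\prod_r\mu_r)+O_R(\ell^{n-1/4})$.
\end{proposition}

\begin{proof}
Let $p\mid\ell$. As $\lambda$ runs over the two square classes of
$\F_p^\times$ and $b$ over $\F_p^n$, the matrix $\lambda bb^{\rm t}$ runs
exactly twice over the symmetric matrices of rank at most one. So there
are $p^n$ such matrices. A nonzero linear form on symmetric matrices
pulls back to a nonzero quadratic form in $b$. By the evaluation of Gauss
sums, a nontrivial additive character summed over these matrices
therefore has absolute value at most $p^{n-1/2}$.

Drop condition (a), and let $\ell'=\ell\prod_{r\in R}r$. Conditions (b)
and (c) define a subset $\mathcal C$ of $V_\Z/\ell'V_\Z$. Since $t$ acts
on $V$ with determinant one, Poisson summation turns the sum into
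$$\Bigl(\frac{\ell}{\ell'}\Bigr)^d\sum_{y\in V_\Z^*}
\widehat\psi\Bigl(\frac{\ell}{\ell'}\,t^*y\Bigr)
\sum_{T\in\mathcal C}e^{2\pi i\,y(T)/\ell'}.$$
The term $y=0$ equals $\widehat\psi(0)\ell^n\prod_r\mu_r$. For $y\neq0$,
the product of the primes dividing $y$ is $O(|y|)$, so the inner sum is
$O_R(\ell^{n-1/2}|y|^{1/2})$. The eigenvalues of $t$ on $V$ are
$\gg t_1^2$, so the Fourier transform is $O_R((t_1^2|y|)^{-d-1})$. The
nonzero $y$ thus contribute
$O_R(\ell^{n-1/2}t_1^{-2d-2})=O_R(\ell^{n-1/4})$.
\end{proof}

\subsection{Estimates in the cusp}

\begin{proposition}\label{cusp}
If $t_1<\ell^{-\sigma}$ and $\ell$ is large, then the sum in
$(\ref{torus})$ is $O(\ell^{n+\epsilon}t_1/\rho(t))$.
\end{proposition}

\begin{proof}
An operator $T$ is determined by the entries
$T_{ij}=\langle e_i,Te_j\rangle\in\OO$ with $i\leq j$. In the
quaternionic case the $T_{ii}$ are pure quaternions. If $T$ contributes
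to the sum, then
\begin{equation}\label{box}
|T_{ij}|\ll\ell\,t_it_j.
\end{equation}
By (b) and the Chinese remainder theorem, we have
\begin{equation}\label{rankone}
JT_{ij}\equiv\lambda\,b_ib_j^{\rm t}\pmod\ell,\qquad
b_1,\ldots,b_N\in(\Z/\ell\Z)^{n/N},
\end{equation}
where $\lambda$ is one of $O(\ell^\epsilon)$ units modulo $\ell$. Here
$J=1$ in the orthogonal case. In the quaternionic case
$J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)
\in M_2(\Z/\ell\Z)=\OO/\ell\OO$, as one sees by applying (\ref{morita})
to the vectors $e_iE_{12}$ and $e_iE_{22}$. Fix $\lambda$. Since $\ell$ is
squarefree, $T_{ii}$ determines $b_i$ up to $O(\ell^\epsilon)$
possibilities, and $T_{ii}=0$ forces $b_i=0$.

The vector $b=(b_i)$ fixes each $T_{ij}$ modulo $\ell$. By (\ref{box}),
each real coordinate of $T_{ij}$ then has $O(\max\{1,t_it_j\})$ possible
values. Comparing with the formula for $\rho$, we find that each $b$ comes
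from $O(\rho(t)^{-1}\prod_{i\leq h}t_i^{-2n/N})$ operators. It remains to
show that the number of vectors $b$ that occur is
\begin{equation}\label{goal}
O\Bigl(\ell^{n+\epsilon}\,t_1\prod_{i\leq h}t_i^{2n/N}\Bigr).
\end{equation}

We first claim that {\it $T_{kk}\neq0$ for some $k\leq h$ with
$t_k\ll t_1$.} Suppose that $T_{11}=\cdots=T_{ii}=0$ for some $i\leq h$.
Then the first $i$ rows of $(T_{ij})$ are divisible by $\ell$. Their
entries in the first $N-i$ columns are $O(\ell t_i/t_{i+1})$ by
(\ref{box}). If $t_i/t_{i+1}$ were small enough, all these entries would
vanish. Then $T$ would preserve the totally isotropic space spanned by
$e_1,\ldots,e_i$, which is the orthogonal complement of
$e_1,\ldots,e_{N-i}$. A self-adjoint operator has the same eigenvalues on
an invariant subspace $U$ as on $W/U^\perp$, so $T$ would have a repeated
eigenvalue, contrary to (a). Hence $t_{i+1}\ll t_i$. Since $t_{h+1}\gg1$
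and $t_1<\ell^{-\sigma}$, this cannot hold for all $i\leq h$. The first
$k$ with $T_{kk}\neq0$ therefore satisfies the claim. We may fix $k$.

\vspace{.05in}
{\it The orthogonal case.} From $T_{kk}\neq0$ we get $\ell t_1^2\gg1$. So
for each $i\leq h$ there are $O(\ell t_i^2)$ choices for $T_{ii}$, and
$O(\ell^{1+\epsilon}t_i^2)$ for $b_i$. The integer $g=\gcd(b_k,\ell)$
divides $T_{kk}$, so $g\ll\ell t_k^2$. As $t_{h+1}=1$, the entry
$T_{k,h+1}$ is a multiple of $g$ of size $O(\ell t_k)$, and by
(\ref{rankone}) it determines $b_{h+1}$ up to $g$ possibilities. This
leaves $O(\ell t_k)=O(\ell t_1)$ choices for $b_{h+1}$. Each other $b_i$
has $\ell$ choices, and (\ref{goal}) follows.

\vspace{.05in}
{\it The quaternionic case.} By (\ref{rankone}), the reduced norm of each
$T_{ii}$ is divisible by $\ell$. The norm of $T_{kk}$ is nonzero because
$\D$ is a division algebra, so $\ell t_1^2\gg\ell^{1/2}$. An anisotropic
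ternary form takes any given value at $O(Y^{1+\epsilon})$ lattice points
of size $O(Y)$: fix one coordinate in an orthogonal basis, and apply the
divisor bound to the remaining binary form. Take $Y=\ell t_i^2$ with
$i\leq h$. The norm of $T_{ii}$ has $O(Y^2/\ell)$ possible values, so
$b_i$ has $O(\ell^{\epsilon}Y^3/\ell)=O(\ell^{2+\epsilon}t_i^6)$. Each
other $b_i$ has $\ell^2$ choices, and (\ref{goal}) follows again.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{count}:} By Proposition~\ref{body},
the main body contributes $O(\ell^n\prod_r\mu_r)+O_R(\ell^{n-1/4})$ to
(\ref{torus}). By Proposition~\ref{cusp}, the cusp contributes
$$\ll\ell^{n+\epsilon}\int_0^{\ell^{-\sigma}}t_1|\log t_1|^{h}\,d^\times t_1
=o(\ell^n)$$
if $\epsilon<\sigma$. $\Box$

\section{Binary forms that are represented locally but not globally}

\subsection{Preliminaries on trace forms}

Let $k$ be a field of characteristic zero and $f$ a binary form of degree
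$n=2m$ over $k$, with discriminant $\Delta(f)\neq0$ and leading
coefficient $a\neq0$. Write $f(x)=f(x,1)$, let $K=k[x]/(f)$, and let
$\theta\in K$ be the image of $x$. The {\it class} of $\alpha\in K^\times$
is its image in $K^\times/k^\times K^{\times2}$. Define the quadratic form
$$\tau_\alpha(z)=\Tr_{K/k}\bigl(\alpha z^2/f'(\theta)\bigr).$$
We call $\alpha$ {\it hyperbolic} if $\tau_\alpha$ is; this depends only on
the class of $\alpha$. By Euler's formula, $1,\theta,\ldots,\theta^{m-1}$
span a totally isotropic subspace for $\tau_1$. Thus $\tau_1$ is
hyperbolic, and $\tau_\alpha$ has determinant $(-1)^m\Nm(\alpha)$ up to
squares.

For $D\in k^\times$, call $u\in k[x]$ {\it $D$-admissible} if $u$ is prime
to $f$ and $-Df$ is a square modulo each irreducible factor of $u$.
Computing the resultant of $u$ and $f$ in two ways gives
\begin{equation}\label{norm}
\Nm(u(\theta))\in(-Da)^{\deg u}\,k^{\times2}.
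\end{equation}
Let $\mathcal G_D(k)$ be the group of classes of the elements $u(\theta)$,
for $D$-admissible $u$ of even degree. It depends only on $D$ modulo
squares. It is the image of the usual descent map on the curve $z^2=-Df$,
and the next two lemmas are versions of known facts about that map
\cite{PS,St,BG}.

\begin{lemma}\label{hyp}
Every class in $\mathcal G_D(k)$ is hyperbolic.
\end{lemma}

\begin{proof}
We may take $u$ squarefree. The form $\tau_1$ attached to the polynomial
$uf$ is hyperbolic. It is the orthogonal sum of $\tau_{1/u(\theta)}$ on
$K$ and the form $\Tr(z^2/(fu'))$ on $k[x]/(u)$. Since $f$ is a constant
times a square modulo $u$, the second summand is similar to the form
$\tau_1$ attached to $u$, which is hyperbolic. Now apply Witt
cancellation.
\end{proof}

Now let $k=\Q_p$ with $p$ odd, and let $f$ be integral. A class is {\it
unramified} if it has a representative of even valuation in every field
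factor of $K$. We say that $f$ is {\it regular at $p$} if
$p^2\nmid\Delta(f)$, $p^2\nmid a$, and $p$ does not divide both of the
first two coefficients of $f$.

\begin{lemma}\label{unram}
Suppose that $f$ is regular at $p$.
\begin{itemize}
\item[{\rm (a)}] If $u$ has even degree and is a product of
$D$-admissible polynomials for various $D\in\Z_p^\times$, then
$u(\theta)$ is unramified.
\item[{\rm (b)}] If $\alpha$ has even valuations, then some fractional
ideal $I$ of the maximal order of $K$ is self-dual for $\tau_\alpha$. In
particular, unramified classes of square norm are hyperbolic. If
$p\mid a$, then $a\theta$ has rank one on $I/pI$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Scale $u$ to be primitive, regard it as a binary form, and pass to
the maximal unramified extension of $\Q_p$, where all units are squares.
Since $p^2\nmid\Delta(f)$, the form $f$ is a product of primitive
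irreducible forms $f_j$, of degree one or two, that are pairwise coprime
modulo $p$. As $\deg u$ is even, the valuation of $u(\theta)$ in the field
defined by $f_j$ has the same parity as that of ${\rm Res}(u,f_j)$.

Let $w$ be a primitive irreducible factor of $u$. Its reduction is a power
of a linear form, so ${\rm Res}(w,f_j)$ is a unit for all $j$ but at most
one. Moreover ${\rm Res}(w,f)$ has even valuation, because $n$ is even and
$f$ is a square modulo $w$. Hence every ${\rm Res}(w,f_j)$ has even
valuation.

(b) For the first two assertions it is enough that $f'(\theta)$ generate
the different of $K$ times the square of an ideal. If $p\nmid a$, then
$\Z_p[\theta]$ is maximal, with different $(f'(\theta))$. If $p\mid a$,
then $f=a(x-\theta_0)g$, where $\theta_0\in\Q_p$ has valuation $-1$, the
polynomial $g\in\Z_p[x]$ is monic, and $\Z_p[x]/(g)$ is maximal. In the
factor $\Q_p$ of $K$, the element $f'(\theta)$ has the even valuation
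$2-n$. In the complementary factor it is a unit times $g'(\theta)$.
Finally, $a\theta$ is a unit in the first factor and a multiple of $p$ in
the second.
\end{proof}

We say that $f$ has {\it type} $(n_1,\ldots,n_s)$ at $p$, where
$\sum n_i=n$, if $f(x)$ is a product modulo $p$ of distinct irreducible
polynomials of these degrees.

\begin{lemma}\label{plane}
\begin{itemize}
\item[{\rm (a)}] If $f$ has type $(1,n-1)$ at $p$, then every class of
square norm is trivial.
\item[{\rm (b)}] If $f$ has type $(1,1,n-2)$ at $p$, then the classes of
square norm form an $\F_2$-plane $H_p$. It has a basis $\kappa,\kappa'$
such that $\kappa+\kappa'$ is its only non-hyperbolic element, and
$$\mathcal G_D(\Q_p)\subset\{0,\kappa\}\ \mbox{ if }D\in\Z_p^\times,\qquad
\mathcal G_D(\Q_p)=\{0,\kappa'\}\ \mbox{ if }D\in p\Z_p^\times.$$
\end{itemize}
\end{lemma}

\begin{proof}
(a) Every square class in an unramified extension of odd degree comes from
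$\Q_p$. So the class contains $(\alpha_1,\alpha_2)$ with
$\alpha_i\in\Q_p^\times$, and the norm condition says that
$\alpha_1\alpha_2$ is a square.

(b) Write $K=\Q_p\times\Q_p\times F$, and let $\theta_1,\theta_2$ be the
roots of $f$ in $\Z_p$. The classes of square norm are those of
$\alpha=(1,\Nm\gamma,\gamma)$ for the four elements
$\gamma\in F^\times/F^{\times2}$. The two with $\gamma$ a unit are the
unramified ones. They are hyperbolic, and we call the nontrivial one
$\kappa$.

If $\gamma$ has odd valuation, then $\tau_\alpha$ is the orthogonal sum of
$\langle1/f'(\theta_1),\Nm\gamma/f'(\theta_2)\rangle$ and $p$ times a
unimodular form. The first summand is unimodular up to isometry, as
$n-2$ is even. By Springer's theorem $\tau_\alpha$ is hyperbolic if and
only if both summands are. Comparing determinants, this happens if and
only if the first summand is hyperbolic. The norms of the two choices of
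$\gamma$ differ by a nonresidue, so exactly one of them gives a hyperbolic
class. Call it $\kappa'$.

The assertion for $D\in\Z_p^\times$ follows from Lemma~\ref{unram}(a). If
$D\in p\Z_p^\times$, choose $x_i\in\theta_i+p\Z_p^\times$ with $-Df(x_i)$
a square. For $u=(x-x_1)(x-x_2)$, the element $u(\theta)$ has valuations
$(1,1,0)$. By Lemma~\ref{hyp} its class is $\kappa'$, and
$\mathcal G_D(\Q_p)$ does not contain $\kappa+\kappa'$.
\end{proof}

\subsection{The classes attached to a representation}

The form $q$ is isometric to a nonzero integer $\lambda$ times the norm
form on the pure quaternions of a division algebra $\B$ over $\Q$.
Replacing $f_0$ and $M$ by $\lambda f_0$ and $|\lambda|M$, we may assume
that $\lambda=1$.

Let $f$ be defined over $\Q$, and write $K_p=K\otimes\Q_p$. A {\it
representation of $Df$} is now a polynomial $v(x)$ of degree $m$, with
pure quaternions in $\B$ as coefficients, such that
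$$v^2=-Df.$$
The element $v(\theta)\in\B\otimes K$ has square zero. It is nonzero in
every factor of $K$, because $f$ is separable.

Suppose that $\B\otimes\Q_p\cong M_2(\Q_p)$. Then $v(\theta)$ is conjugate
under $\SL_2(K_p)$ to $\delta E_{12}$ for some $\delta\in K_p^\times$,
unique up to squares. Explicitly,
\begin{equation}\label{nilp}
v(\theta)=\delta\begin{pmatrix}-st&s^2\\-t^2&st\end{pmatrix}
\end{equation}
for some $s,t\in K_p$. Let $\delta_p(v)$ be the class of $\delta$. It is
unchanged when $v$ is conjugated by a constant matrix. After a generic
such conjugation, the upper right entry $u$ of $v$ has degree $m$ and is
prime to $f$. The equation $v^2=-Df$ shows that $u$ is $D$-admissible.
Therefore
\begin{equation}\label{mumford}
\delta_p(v)\mbox{ is the class of }u(\theta)\mbox{ for a $D$-admissible }
u\in\Q_p[x]\mbox{ of degree }m.
\end{equation}

These local classes need not come from an element of $K$, but the product
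of two of them does. For representations $v$ of $Df$ and $v'$ of $D'f$,
with leading coefficients $v_0$ and $v_0'$, set
$$\xi(v,v')=-\Trd\bigl(v(\theta)v'(\theta)\bigr)\in K.$$
Call the pair {\it general} if $\xi(v,v')$ is invertible and
$\Trd(v_0v_0')^2\neq4v_0^2v_0'^2$. This can always be arranged by
conjugating $v'$ by an element of a Zariski dense open subset of
$\B^\times$.

\begin{lemma}\label{pair}
Let $(v,v')$ be general, and put $\xi=\xi(v,v')$.
\begin{itemize}
\item[{\rm (a)}] If $\B$ splits at $p$, then the class of $\xi$ at $p$ is
$\delta_p(v)\delta_p(v')$.
\item[{\rm (b)}] $\Nm(\xi)\in(DD')^m\,\Q^{\times2}$.
\item[{\rm (c)}] At any place $\nu$ where $D/D'$ is a square, the class of
$\xi$ lies in $\mathcal G_D(\Q_\nu)$.
\end{itemize}
\end{lemma}

\begin{proof}
By (\ref{nilp}) we have $\xi=\delta\delta'(st'-s't)^2$, which is (a). By
(a), (\ref{norm}) and (\ref{mumford}), assertion (b) holds in $\Q_p$ for
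almost all $p$, and hence in $\Q$.

For (c), work over $\Q_\nu$ and scale $v'$ so that $D'=D$. Then $v+v'$ and
$w'=v-v'$ anticommute. Write $v+v'=gw$, where $g\in\Q_\nu[x]$ and the
coordinates of $w$ have no common root. Put $u=w^2\in\Q_\nu[x]$. We have
$$g^2u=-2Df+\Trd(vv'),\qquad g^2u+w'^2=-4Df.$$
Since the pair is general, $g^2u$ has degree $n$ and is prime to $f$. So
$u$ has even degree, and $u(\theta)$ has the class of $\xi$.

Let $x_0$ be a root of $u$. Then $w(x_0)$ is a nonzero nilpotent, so $\B$
splits over $\Q_\nu(x_0)$. The matrix $w'(x_0)$ anticommutes with $w(x_0)$
and so preserves its kernel. It therefore has an eigenvalue in
$\Q_\nu(x_0)$, whose square is $-4Df(x_0)$. Thus $u$ is $D$-admissible.
\end{proof}

\subsection{A family of binary forms and its twists}\label{family}

Over a local field, every form close to $f_0$ is represented by $q$.
Indeed, if $f_0=q(g_1,g_2,g_3)$, then the $g_i$ have no common root, so
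their span contains two coprime forms of degree $m$. The ideal that they
generate then contains all forms of degree $n$. This says that the map
$g\mapsto q(g)$ is a submersion at $(g_1,g_2,g_3)$. Also
$f_0(1,0)\neq0$, as one sees at a place where $q$ is anisotropic.

Replace $M$ by a multiple of itself, with set of prime factors $S$, so
that the following conditions hold.
\begin{itemize}
\item We have $8\mid M$, and $\B$ is split at all primes outside $S$.
\item Every $f\equiv f_0\pmod M$ is represented over $\Q_p$ for $p\in S$,
and its leading coefficient has the same valuation at $p$ as that of $f_0$.
\item For $p\notin S$, any polynomial of degree at most $n$ over $\F_p$
that is not a constant times a square takes a nonzero square value. (By
Weil's bound this holds for all large $p$.)
\end{itemize}
Fix a prime $c\equiv1\pmod M$. Fix a small closed box $\mathcal U$
centered at $f_0$, consisting of real forms that are represented over $\R$
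and have nonzero discriminant and leading coefficient. Let $\FF(X)$ be the
set of integral forms $f\in X\mathcal U$ that are congruent to $f_0$
modulo $M$, have type $(1,n-1)$ at $c$, and are regular at all $p\notin S$.

\begin{lemma}\label{size}
For large $X$ we have $\#\FF(X)\gg X^{n+1}$.
\end{lemma}

\begin{proof}
Each local condition has positive density, and regularity at $p$ is a
condition modulo $p^2$ of density $1-O(p^{-2})$. So it suffices to show
that $O(X^{n+1}/Y)+o(X^{n+1})$ forms in $X\mathcal U$ fail to be regular
at some prime $p>Y$. This is immediate for the two conditions on the
coefficients, and for the condition $p^2\nmid\Delta(f)$ when
$p\leq X^{1/2}$. The remaining case follows from the tail estimate of
Bhargava, Shankar and Wang \cite[Theorem~5]{BSW}. It implies that only
$o(X^{n+1})$ integral binary forms of degree $n$ and height $O(X)$ have
discriminant divisible by $p^2$ for some prime $p>X^{1/2}$.
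\end{proof}

Let $R$ be a finite set of primes congruent to $1$ modulo $cM$. The prime
$c$ and the primes of $R$ are squares at every place in
$S\cup\{\infty\}$, and $c$ is a square modulo each $r\in R$ by quadratic
reciprocity. For $f\in\FF(X)$, let $R_f$ be the set of $r\in R$ at which
$f$ has type $(1,1,n-2)$. The {\it twists} of $f$ are the forms $Df$ and
$cDf$, where $D$ runs over the positive divisors of $\prod_{r\in R_f}r$.

\begin{lemma}\label{local}
Every twist $\tilde f$ of a form $f\in\FF(X)$ is locally represented and
is congruent to $f_0$ modulo $M$.
\end{lemma}

\begin{proof}
Only representability at a prime $p\notin S$ needs an argument. There is
an $x_0\in\Q_p$ for which $-\tilde f(x_0)$ is a nonzero square. If $p$
divides the integer $\tilde f/f$, this holds because $f$ has a simple root
in $\Z_p$. Otherwise it follows from the choice of $S$, since
$p^2\nmid\Delta(f)$ prevents $f$ from being a constant times a square
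modulo $p$.

Let $u=(x-x_0)^m$, and let $b$ be the Taylor polynomial of
$(-\tilde f)^{1/2}$ at $x_0$ of degree less than $m$. Then
$-\tilde f=b^2+uw$ with $\deg w=m$, and
$\left(\begin{smallmatrix}b&u\\w&-b\end{smallmatrix}\right)$ is a
representation over $\Q_p$.
\end{proof}

\subsection{A reciprocity law for twists}

Call $f\in\FF(X)$ {\it exceptional} if all its twists are represented over
$\Q$.

\begin{proposition}\label{sink}
Let $f$ be exceptional.
\begin{itemize}
\item[{\rm (a)}] If $m$ is even, then some twist of $f$ has a
representation $v$ such that $\delta_p(v)$ is unramified for all
$p\nmid cM$ and trivial for all $p\in R_f$.
\item[{\rm (b)}] If $m$ is odd, then there is a $\gamma\in K^\times$ with
$\Nm(\gamma)\in c\,\Q^{\times2}$ whose class is unramified at all
$p\nmid cM$ and trivial at all $p\in R_f$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose representations $v_D$ of $Df$ and $v_{cD}$ of $cDf$. Conjugating
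them one at a time, we may assume that any two form a general pair. For
$p\notin S$ and $D\neq D'$, define a local class $x_{D,p}$ and an element
$\alpha\in K^\times$ by
$$\begin{array}{lll}
x_{D,p}=\delta_p(v_D),&\alpha=\xi(v_D,v_{D'})&\mbox{if $m$ is even},\\[.05in]
x_{D,p}=\mbox{the class of }\gamma_D:=\xi(v_D,v_{cD}),&
\alpha=\gamma_D\gamma_{D'}&\mbox{if $m$ is odd}.
\end{array}$$
By Lemma~\ref{pair}, the norm of $\alpha$ is a square and its class at $p$
is $x_{D,p}+x_{D',p}$, in additive notation. When $m$ is odd we also have
$\Nm(\gamma_D)\in c\,\Q^{\times2}$.

If $p\nmid cM$ and $p\notin R_f$, then $x_{D,p}$ is unramified by
(\ref{mumford}) and Lemmas~\ref{pair}(a) and~\ref{unram}(a). If
$r\in R_f$, then $x_{D,r}\in\mathcal G_D(\Q_r)$. This follows from
(\ref{mumford}) if $m$ is even, and from Lemma~\ref{pair}(c) if $m$ is
odd. So it suffices to find a $D$ for which the vector
$$x_D=(x_{D,r})_{r\in R_f}\in\bigoplus_{r\in R_f}H_r$$
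vanishes.

The form $\tau_\alpha$ is hyperbolic at every place outside $R_f$. At
places in $S\cup\{\infty\}$ this follows from Lemmas~\ref{pair}(c)
and~\ref{hyp}, at $c$ from Lemma~\ref{plane}(a), and elsewhere from
Lemma~\ref{unram}(b). It has the dimension and determinant of a
hyperbolic form. By the product formula for Hasse invariants, it is
therefore non-hyperbolic at an even number of primes of $R_f$.

Give each $H_r$ its nonzero alternating form, and $\bigoplus H_r$ the sum
of these forms. The classes $x_{D,r}$ and $x_{D',r}$ lie in
$\{0,\kappa,\kappa'\}$, so their sum is non-hyperbolic exactly when they
pair to $1$. Hence {\it the vectors $x_D$ span a totally isotropic
subspace $U$.}

Let $\Lambda_D$ be the direct sum of the lines $\{0,\kappa'\}\subset H_r$
for $r\mid D$ and $\{0,\kappa\}\subset H_r$ for $r\nmid D$. By
Lemma~\ref{plane}(b) we have $x_D\in U\cap\Lambda_D$. Choose $D$ so that
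$U\cap\Lambda_D$ is as small as possible. Suppose that it contains a
vector $x$ with $x_r\neq0$, and let $D'$ differ from $D$ only at $r$. Any
$y\in U\cap\Lambda_{D'}$ is orthogonal to $x$, which forces $y_r=0$. So
$U\cap\Lambda_{D'}$ is contained in $U\cap\Lambda_D$ and omits $x$, a
contradiction. Thus $U\cap\Lambda_D=0$, and $x_D=0$.
\end{proof}

\subsection{The integral operator attached to an exceptional form}

We use the notation of Section~2, in the quaternionic case with $\D=\B$ if
$m$ is even and in the orthogonal case if $m$ is odd. For a good prime
$r$, define $Z_r\subset V(\F_r)$ as follows. An operator lies in $Z_r$ if
its characteristic polynomial $P$ has type $(1,1,n-2)$, and
\begin{equation}\label{test}
(z_1,z_1)\,(z_2,z_2)\,P'(\lambda_1)\,P'(\lambda_2)
\end{equation}
is a nonresidue, where $z_1,z_2\in\bar L_r$ are eigenvectors for the two
roots $\lambda_1,\lambda_2\in\F_r$ of $P$.

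\begin{proposition}\label{lattice}
There are a finite set $\mathcal L$ of lattices and a constant $\eta>0$,
both independent of $R$ and $X$, with the following properties.
\begin{itemize}
\item[{\rm (a)}] Let $f\in\FF(X)$ be exceptional, and let $\ell$ be the
prime-to-$M$ part of $|a|$. Then some $L\in\mathcal L$ has an operator
$T\in V_\Z$ with characteristic polynomial $a^{n-1}f(x/a)$, which has rank
one modulo each $p\mid\ell$ and lies outside $Z_r$ modulo each $r\in R$.
\item[{\rm (b)}] For each $L\in\mathcal L$, all primes $p\nmid cM$ are
good, and $Z_r$ has density at least $\eta$ for all primes
$r\equiv1\pmod{cM}$.
\end{itemize}
\end{proposition}

\begin{proof}
If $m$ is odd, let $W=K$ with the form $\tau_\gamma$, for $\gamma$ as in
Proposition~\ref{sink}(b). Its determinant is $(-1)^mc$, so it is not
hyperbolic.

If $m$ is even, take $v$ as in Proposition~\ref{sink}(a), write $v$ for
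$v(\theta)$, and set
$$W=v\,(\B\otimes K),\qquad
\langle vs,vs'\rangle=\Tr_{K/\Q}\bigl(\bar s\,v\,s'/f'(\theta)\bigr)\in\B.$$
This form is well defined and skew-Hermitian because $\bar v=-v$. For
$p\nmid M$, identify $\OO_p$ with $M_2(\Z_p)$ and write
$v=g\,\delta E_{12}\,\bar g$ with $g\in\SL_2(K_p)$. The map
$z\mapsto vgzE_{22}$ identifies $K_p$ with $(W\otimes\Q_p)E_{22}$, and it
carries $\tau_\delta$ to the form (\ref{morita}). So $W$ is nondegenerate
of dimension $m$. The norm of $\delta$ is a square, by (\ref{norm}) and
(\ref{mumford}).

In both cases let $T$ be multiplication by the algebraic integer
$a\theta$. At each $p\nmid cM$, the space $W$ corresponds to
$\tau_{\alpha_p}$ for an element $\alpha_p$ of unramified class, which can
be taken to be a unit for almost all $p$. After scaling the form on $W$
by a rational number, we may assume that all the $\alpha_p$ have even
valuations.

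We now specify $L$ locally. Start with any lattice stable under $\OO$ and
the maximal order of $K$. It is self-dual at almost all primes. At the
finitely many $p\nmid cM$ where it is not, and at the primes dividing
$\ell$, replace it by the lattice given by Lemma~\ref{unram}(b).

At $p\mid cM$, take $L_p$ maximal among the $T$-stable $\OO_p$-lattices
with $L_p\subset L_p^\vee$. Then $pL_p^\vee\subset L_p$. Otherwise, let
$k\geq2$ be minimal with $p^kL_p^\vee\subset L_p$. The lattice
$L_p+p^{k-1}L_p^\vee$ would then be $T$-stable, integral and strictly
larger than $L_p$.

Thus $L\subset L^\vee\subset(cM)^{-1}L$. Lattices of given rank and
bounded discriminant fall into finitely many isometry classes, by the
Jordan--Zassenhaus theorem and \cite[Theorem~6.9]{BH}. Let $\mathcal L$
represent the classes that arise in this way from some $f$ and some $R$.

The rank condition in (a) holds by Lemma~\ref{unram}(b). Suppose that the
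characteristic polynomial of $T$ has type $(1,1,n-2)$ at $r\in R$. Then
$r\nmid a$ and $r\in R_f$. Up to squares, (\ref{test}) is the product of
the two $\Q_r$-components of $\alpha_r$. This product is a square, since
the class of $\alpha_r$ is trivial. This proves (a).

For (b), let $r\equiv1\pmod{cM}$. The space $\bar L_r$ has determinant
$(-1)^m$ up to squares, as $c$ is a square modulo $r$. Let $P$ be any monic
polynomial of type $(1,1,n-2)$ over $\F_r$. Let
$\alpha=(1,\Nm\gamma_0,\gamma_0)\in\F_r[x]/(P)$, where $\gamma_0$ is a
nonsquare in the factor of degree $n-2$. The form $\Tr(\alpha z^2/P')$ also
has determinant $(-1)^m$, so it is isometric to $\bar L_r$. Multiplication
by $x$ then gives an element of $Z_r$, whose stabilizer in the orthogonal
group has order $8$. There are $\gg r^n$ choices of $P$, and the
orthogonal group has order $\gg r^{n(n-1)/2}$. Hence $\#Z_r\gg r^d$, with
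an implied constant depending only on $n$.
\end{proof}

\subsection{Proofs of the main theorems}

\noindent{\bf Proof of Theorem~\ref{main}:} For $f\in\FF(X)$, the ratio
$a/\ell$ is a constant, and $\ell\asymp X$ is squarefree and prime to $cM$.
So for the operators $T$ of Proposition~\ref{lattice}, the characteristic
polynomial of $T/\ell$ lies in a fixed compact set $\Omega$ of separable
polynomials. The form $f$ is determined by $\ell$ and the orbit of $T$.

The number of $f\in\FF(X)$ for which some $r\in R$ divides $\ell$ is
$O(X^{n+1}\sum_{r\in R}1/r)$. For the other values of $\ell$ we apply
Theorem~\ref{count} to each $L\in\mathcal L$, with $Y_r$ the complement of
$Z_r$, and sum over $\ell$. The number of exceptional forms in $\FF(X)$ is
thus at most
$$C'\Bigl((1-\eta)^{\#R}+\sum_{r\in R}\frac1r\Bigr)X^{n+1}+o(X^{n+1}),$$
where $C'$ does not depend on $R$.

The family $\FF(X)$ does not depend on $R$ either. By Dirichlet's theorem
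we may take $R$ to consist of many very large primes. By
Lemma~\ref{size}, we can fix $R$ so that at most half of $\FF(X)$ is
exceptional for all large $X$.

Each of the other $\gg X^{n+1}$ forms has a twist that is not represented
over $\Q$. By Lemma~\ref{local}, that twist is locally represented and
congruent to $f_0$ modulo $M$. It has height $O_R(X)$, and it is a twist
of at most $2^{\#R+1}$ forms. As this holds for all large $X$, these twists
have positive lower density. $\Box$

\vspace{.1in}
Theorem~\ref{squares} is the case $q=\langle1,1,1\rangle$, $f_0=x^n+y^n$
and $M=1$.

\vspace{.1in}
\noindent{\bf Proof of Corollary~\ref{brauer}:} Let $q$ be the norm form
on the pure quaternions of $\B$. By Theorem~\ref{main}, for a positive
proportion of separable $f$, the form $-f$ is represented locally but not
over $\Q$. A representation over $\Q_\nu$ embeds
$\Q_\nu(C)=\Q_\nu(x,\sqrt f)$ in $\B\otimes\Q_\nu(x)$, so this field splits
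$\B$.

If $\Q(C)$ split $\B$, it would embed in $\B\otimes\Q(x)$, and $q$ would
represent $-f(x)$ over $\Q(x)$. By the Cassels--Pfister theorem
\cite[Chapter~IX]{Lam}, a polynomial represented over $\Q(x)$ by a rational
quadratic form is represented by it over $\Q[x]$. Since $q$ is
anisotropic, the three polynomials would have degree at most $g+1$.
Homogenizing them would give a representation of $-f$ over $\Q$, a
contradiction. $\Box$

\begin{thebibliography}{99}

\bibitem{Bh} M.~Bhargava, A positive proportion of plane cubics fail the
Hasse principle, arXiv:1402.1131.

\bibitem{BG} M.~Bhargava and B.~H.~Gross, The average size of the
2-Selmer group of Jacobians of hyperelliptic curves having a rational
Weierstrass point, arXiv:1208.1007.

\bibitem{BGW} M.~Bhargava, B.~H.~Gross and X.~Wang, A positive proportion
of locally soluble hyperelliptic curves over $\Q$ have no point over any
odd degree extension, {\it J. Amer. Math. Soc.} {\bf 30} (2017), 451--493.

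\bibitem{BS} M.~Bhargava and A.~Shankar, Binary quartic forms having
bounded invariants, and the boundedness of the average rank of elliptic
curves, {\it Ann. of Math.} {\bf 181} (2015), 191--242.

\bibitem{BSS} M.~Bhargava, A.~Shankar and A.~Swaminathan, The second
moment of the size of the 2-Selmer group of elliptic curves,
arXiv:2110.09063.

\bibitem{BSW} M.~Bhargava, A.~Shankar and X.~Wang, Squarefree values of
polynomial discriminants II, {\it Forum Math. Pi} (2025); arXiv:2207.05592.

\bibitem{Bo} A.~Borel, {\it Introduction aux groupes arithm\'etiques},
Hermann, Paris, 1969.

\bibitem{BH} A.~Borel and Harish-Chandra, Arithmetic subgroups of
algebraic groups, {\it Ann. of Math.} {\bf 75} (1962), 485--535.

\bibitem{CEP} J.~W.~S.~Cassels, W.~J.~Ellison and A.~Pfister, On sums of
squares and on elliptic curves over function fields, {\it J. Number
Theory} {\bf 3} (1971), 125--149.

\bibitem{HM} J.~Huisman and L.~Mah\'e, Geometrical aspects of the level of
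curves, {\it J. Algebra} {\bf 239} (2001), 647--674.

\bibitem{Lam} T.~Y.~Lam, {\it Introduction to quadratic forms over
fields}, Amer. Math. Soc., 2005.

\bibitem{La} E.~Landau, \"Uber die Darstellung definiter Funktionen durch
Quadrate, {\it Math. Ann.} {\bf 62} (1906), 272--285.

\bibitem{MR} B.~Mazur and K.~Rubin, Ranks of twists of elliptic curves and
Hilbert's tenth problem, {\it Invent. Math.} {\bf 181} (2010), 541--575.

\bibitem{PR} B.~Poonen and E.~Rains, Random maximal isotropic subspaces
and Selmer groups, {\it J. Amer. Math. Soc.} {\bf 25} (2012), 245--269.

\bibitem{PS} B.~Poonen and E.~F.~Schaefer, Explicit descent for Jacobians
of cyclic covers of the projective line, {\it J. Reine Angew. Math.}
{\bf 488} (1997), 141--188.

\bibitem{Po} Y.~Pourchet, Sur la repr\'esentation en somme de carr\'es des
polyn\^omes \`a une ind\'etermin\'ee sur un corps de nombres
alg\'ebriques, {\it Acta Arith.} {\bf 19} (1971), 89--104.

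\bibitem{St} M.~Stoll, Implementing 2-descent for Jacobians of
hyperelliptic curves, {\it Acta Arith.} {\bf 98} (2001), 245--277.

\bibitem{Sw} A.~Swaminathan, A new parametrization for ideal classes in
rings defined by binary forms, and applications, {\it J. Reine Angew.
Math.} {\bf 798} (2023).

\bibitem{Wi} E.~Witt, \"Uber ein Gegenbeispiel zum Normensatz, {\it Math.
Z.} {\bf 39} (1935), 462--467.

\end{thebibliography}

\end{document}
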